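\documentclass[11pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newcommand{\e}{\epsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\umu}{\underline{\mu}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sJ}{\mathsf J}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bK}{\mathbb K}
\DeclareMathOperator{\Disc}{Disc}

\title{\bf All the isolas of modulational instability\\ of Stokes waves exist at every finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
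We prove that, for \emph{every} depth $h>0$ and \emph{every} integer $p\ge2$, the $p$-th high-frequency isola is present in the spectrum of all Stokes waves of sufficiently small amplitude $\e$. This removes the exceptional depths from the theorem of Berti, Corsi, Maspero and Ventura and proves the existence part of their conjecture on degenerate depths. The isola is asymptotically an ellipse of size $\e^{p+2\mathtt k}$, for a finite integer $\mathtt k\geq 0$. Moreover, at every depth, all the isolas are present simultaneously for all small amplitudes outside a countable set. The proof is arithmetic. It combines classical transcendence theorems with $\ell$-adic analytic continuation of the Stokes expansion.

\section{Introduction}

A Stokes wave is a periodic gravity wave which travels at constant speed without changing shape. We consider the $2\pi$-periodic Stokes waves of amplitude $0<\e\ll1$ in depth $h\in(0,\infty)$, normalized as in \cite[Theorem 2.3]{BCMV}. In the frame of the wave, small longitudinal perturbations evolve according to a Hamiltonian operator $\cL_\e(h)$ with periodic coefficients.

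At $\e=0$ two spectral bands of opposite Krein signature collide at each point of a sequence $\im\omega_*^{(p)}(h)\to\im\infty$, $p=2,3,\dots$. Each collision may generate a small closed curve of unstable spectrum, called the $p$-th \emph{isola}.

\begin{itemize}
\item {\sc Question:} \emph{Does every collision generate an isola, whatever the depth?}
\end{itemize}

We show that the answer is yes.

\begin{teo}\label{thm:main}
Let $h>0$ be arbitrary.
\begin{itemize}
\item[(i)] For any $p\ge2$ there is $\e_p(h)>0$ such that, for all $0<\e\le\e_p(h)$, the spectrum $\sigma_{L^2(\bR)}(\cL_\e(h))$ contains $p-1$ disjoint isolas, near $\im\omega_*^{(2)}(h),\dots,\im\omega_*^{(p)}(h)$, and their complex conjugates.
\item[(ii)] There are $\e_*(h)>0$ and an at most countable set $\mathcal Z_h$ such that, for all $\e\in(0,\e_*(h))\setminus\mathcal Z_h$, the spectrum contains the $p$-th isola for every $p\ge2$. These isolas are pairwise disjoint.
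\end{itemize}
\end{teo}

We first review what is known. The unstable spectrum near the origin is the Benjamin--Feir instability, see \cite{BrM,NS,BMV1}. The high-frequency isolas were computed numerically by Deconinck and Oliveras \cite{DO} and expanded formally in \cite{CDT}. The first one was obtained rigorously in \cite{HY} in finite depth and in \cite{BMV4} in deep water.

Berti, Corsi, Maspero and Ventura \cite{BCMV} proved that the $p$-th isola exists whenever a certain analytic function $\beta_1^{(p)}(h)$ is not zero, and that $\beta_1^{(p)}\not\equiv0$. This gives (i) outside a discrete set of depths which grows with $p$. The functions $\beta_1^{(p)}$ do have zeros: numerically, $h\approx1.849$ for $p=2$, $h\approx0.821$ for $p=3$, and $h\approx0.567,\,1.256$ for $p=4$, see \cite{BCMV,BCMV2}. For these \emph{degenerate depths} it is conjectured in \cite[Section 1.1]{BCMV} that
\begin{itemize}
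\item[{\bf (E)}] the $p$-th isola still exists;
\item[{\bf (O)}] its size is of order $\e^{p+2}$.
\end{itemize}

More recently, the instability of small Stokes waves in finite depth, for which one unstable band suffices, has been established in \cite{LU}. Rodrigues, Sun and Yang \cite{RSY} constructed analytic instability indices along global branches of Stokes waves. They deduced that generic waves have infinitely many isolas, and that generic small waves have all of them. The non-triviality of their indices is taken from \cite{BCMV}, so these two statements exclude a countable set of depths. To our knowledge no previous result covers all the pairs $(p,h)$.

\subsection{Main result}

By Bloch--Floquet theory, $\sigma_{L^2(\bR)}(\cL_\e)$ is the union over $\mu\in\bR$ of the $L^2(\mathbb T)$-spectra of
\begin{equation}\label{L}
\cL_{\mu,\e}=\begin{bmatrix}\im D_\mu\circ(c_h+p_\e(x))&D_\mu\tanh\big((h+f)D_\mu\big)\\ -(1+a_\e(x))&\im(c_h+p_\e(x))D_\mu\end{bmatrix},\qquad D_\mu:=-\im\partial_x+\mu .
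\end{equation}
Here $c_h=\sqrt{\tanh h}$, while the even functions $p_\e,a_\e$ and the constant $f=f_\e$ are determined by the wave, see Section \ref{sec:stokes}. Let $\Omega(k):=\sqrt{k\tanh(hk)}$. The $p$-th collision occurs at the unique $\umu>0$ such that
\[
c_h\umu+\Omega(\umu)=c_h(\umu+p)-\Omega(\umu+p)=:\omega_*^{(p)}(h).
\]

\begin{teo}[Unstable isola at any depth]\label{thm:main2}
For any $h>0$ and $p\ge2$ there are an integer $\mathtt k\ge0$, constants $\mathtt b\ne0$ and $S_1,T_1>0$, and real analytic functions
\[
b(\e)=\mathtt b\,\e^{p+2\mathtt k}(1+O(\e^2)),\qquad \mu(\e)=\umu+O(\e^2),\qquad y(\e)=\omega_*^{(p)}(h)+O(\e^2),
\]
with the following property. For small $\e>0$ and $\mu$ near $\umu$, the two eigenvalues of $\cL_{\mu,\e}$ near $\im\omega_*^{(p)}(h)$ have nonzero real part precisely when $\mu$ lies in an open interval around $\mu(\e)$, of length $4T_1^{-1}|b(\e)|(1+O(\e^2))$. On the closure of this interval they describe a closed convex analytic curve
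\begin{equation}\label{ellipse}
\lambda=\im y(\e)+|b(\e)|(\mathsf x+\im\mathsf y),\qquad \mathsf x^2+(T_1/S_1)^2\mathsf y^2=1+O(\e^2).
\end{equation}
One has $\mathtt k=0$ if and only if $\beta_1^{(p)}(h)\ne0$.
\end{teo}

Some comments follow.
\begin{enumerate}
\item {\bf Degenerate depths.} Theorem \ref{thm:main2} proves {\bf (E)} for all finite depths and all $p$. It does \emph{not} prove {\bf (O)}: at a degenerate depth we obtain $1\le\mathtt k<\infty$, with no explicit upper bound. Infinite depth is not treated.
\item {\bf Larger amplitudes.} Proposition \ref{prop:unif} applies on any compact interval of amplitudes to which the branch extends analytically with $c_h+p_\e>0$ and $1+a_\e>0$. On such an interval all the isolas of sufficiently large index are present, outside a countable set of amplitudes.
\item {\bf Normalization.} As in \cite{BCMV}, the depth $h$ is fixed along the branch, so the conformal depth $h+f_\e$ varies. The proof uses this variation. In \cite{RSY} the same small waves are grouped into branches of fixed conformal depth, and we make no claim about those branches.
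\end{enumerate}

\subsection{Ideas of proof}

The isola is missing only if a coupling function $b(\e)$ vanishes identically. We assume $b\equiv0$ and reach a contradiction, without computing the higher Taylor coefficients of $b$.

\smallskip\noindent{\bf (1) Algebraic form.} The spectral problem has Taylor coefficients which are \emph{rational} functions of $\mu$, of the rescaled eigenvalue, and of
\begin{equation}\label{expo}
q=e^{-2(h+f)},\qquad Q=e^{-2(h+f)\mu}.
\end{equation}
We regard $q,Q$ as independent variables. This gives access to a non-physical limit in which the leading coupling coefficient is dominated by a single term. It follows that, for fixed $q$, the degenerate collisions are isolated (Lemma \ref{lem:isolated}).

\smallskip\noindent{\bf (2) Transcendence.} The exponentials \eqref{expo} have every prime $\ell$ in their Taylor denominators. If $e^{-2h}$ is transcendental, no large prime occurs in the denominators of the other equations, and this is incompatible with $b\equiv0$. If $e^{-2h}$ is algebraic, then $h$ is transcendental, and this forces $\mu(\e)$ to be a rational constant.

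\smallskip\noindent{\bf (3) Constant Floquet exponent.} This is the hardest case, because $\ell$ may divide the divisors of the perturbation series. We show that such ``resonances'' are sparse, and continue the double eigenvalue $\ell$-adically across them. We reach a radius at which the term of degree $\ell$ in the logarithm becomes visible, and there a discriminant cannot vanish.

\smallskip
Several ingredients are borrowed. The $2\times2$ reduction and the role of the maximal harmonics come from \cite{BCMV}. Passing from (i) to (ii) through analytic high-frequency indices is the strategy of \cite{RSY}; we include a short proof adapted to our branch. Excluding spectral coincidences by transcendence goes back to Siegel's work on the zeros of Bessel functions. Playing integrality against the exponential is classical since Eisenstein and Dwork, see \cite{DGS}. Our count of resonances is the difference argument used for discrete exponentials, cf.\ \cite{GS}, and our count of poles is modelled on Siegel's treatment of small divisors \cite{Si}.

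Section \ref{sec:2} reduces Theorem \ref{thm:main2} to $b\not\equiv0$. Sections \ref{sec:3}, \ref{sec:4} and \ref{sec:5} carry out the three steps above. Section \ref{sec:6} proves Theorem \ref{thm:main}(ii). Appendix \ref{app} contains the explicit computations on the Stokes wave.

\smallskip\noindent{\bf Notation.} Until Section \ref{sec:6}, $h$ and $p$ are fixed. We write $\langle\cdot\rangle$ for the mean over a period, $D=-\im\partial_x$, and
\[
q_0:=e^{-2h},\quad Q_0:=q_0^{\umu},\quad w_0:=\omega_*^{(p)}/c_h>0,\quad t(q):=\frac{1-q}{1+q},\quad t:=t(q_0)=\tanh h .
\]

\section{Isolas of unstable eigenvalues}\label{sec:2}

We use the following facts from \cite[Lemmata 2.7, 2.9, 4.1, 4.2 and Theorem 5.3]{BCMV}. The eigenvalue $\im\omega_*^{(p)}$ of $\cL_{\umu,0}$ is exactly double, with eigenvectors on the harmonics $0$ and $p$. For $(\mu,\e)$ near $(\umu,0)$, the operator $\cL_{\mu,\e}$ acts on the corresponding spectral subspace, in an analytic basis, as
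\begin{equation}\label{2x2}
\frac{\im S}{2}\,\mathrm{Id}+\begin{pmatrix}-\im T/2&\beta\\ \beta&\im T/2\end{pmatrix}.
\end{equation}
The functions $S$, $T$ and $\e^{-p}\beta$ are real analytic in $(\mu,\e)$ and even in $\e$. At $(\umu,0)$ one has $T=0$, $T_1:=\partial_\mu T>0$, $S_1:=\partial_\mu S>0$ and $\e^{-p}\beta=\beta_1^{(p)}(h)$.

Let $\mu(\e)$ be the even analytic solution of $T(\mu(\e),\e)=0$, and set
\[
b(\e):=\beta(\mu(\e),\e),\qquad y(\e):=\tfrac12S(\mu(\e),\e).
\]

\begin{teo}\label{thm:b}
For any $h>0$ and $p\ge2$ the function $b$ is not identically zero.
\end{teo}

Theorem \ref{thm:b} follows from Propositions \ref{prop:trans}, \ref{prop:alg} and \ref{prop:lock} below.

\begin{proof}[Proof of Theorems \ref{thm:main2} and \ref{thm:main}(i)]
The function $\e^{-p}b$ is analytic, even and not identically zero. This defines $\mathtt k$ and $\mathtt b$. In the coordinates $(T,\e)$,
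\[
\beta=b+O(\e^pT),\qquad S=2y+(S_1/T_1+O(\e^2))T+O(T^2).
\]
The eigenvalues of \eqref{2x2} are $\im S/2\pm\sqrt{\beta^2-T^2/4}$. They have nonzero real part exactly when $|T|<2|\beta|$, which implies $|T|\le3|b|$. For $T=2|b|s$ they have the form \eqref{ellipse} with
\[
\mathsf x^2=1-s^2+O(\e^p),\qquad \mathsf y=(S_1/T_1)s+O(\e^2),
\]
and the remainders are analytic in $|s|\le2$. All the assertions follow.
\end{proof}

\section{Algebraic form of the spectral problem}\label{sec:3}

\subsection{The Stokes wave}\label{sec:stokes}

In \cite[Section 3.1]{BCMV} the free surface is parametrized by $X=x+\mathfrak p_\e(x)$, $Y=\eta_\e(X)$. This is the boundary value of a conformal map defined on a strip of depth $H=h+f$, where $f=\langle Y\rangle$. Thus $X'=1+K(Y-f)$ with $K:=D\coth(HD)$.

Let $c$ be the speed and $\gamma:=c^2$. In the moving frame the complex potential is $-c$ times the conformal variable. Hence the surface velocity is $-c(X',Y')/J$, where $J:=X'^2+Y'^2$. Bernoulli's law and the definitions of $p_\e,a_\e$ become
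\begin{equation}\label{conf}
(\gamma-2Y)J=\gamma,\qquad \frac{c_h+p_\e}{c}=\varrho:=1-\frac{2Y}\gamma,\qquad 1+a_\e=A:=\frac{1+\gamma\varrho(\varrho Y')'}{X'} .
\end{equation}
The first cosine coefficient of $Y$ is an odd analytic function $\e+O(\e^3)$. In Sections \ref{sec:3}--\ref{sec:5} and in the Appendix we take it as the amplitude, and still call it $\e$.

We treat $q=e^{-2H}$ as a variable and write
\[
Y-f=\e\Big(\cos x+\sum_{n\ge2}(1-q^n)z_n\cos nx\Big),\qquad
X'=1+\e\Big(\frac{\cos x}{t(q)}+\sum_{n\ge2}n(1+q^n)z_n\cos nx\Big).
\]
Let $\Gamma:=\gamma-2f$. Define $f$ and $\Phi_n$ as functions of $(\e,q,\Gamma,z)$ by
\begin{equation}\label{Phi}
\tfrac12\big(\Gamma-2(Y-f)\big)J=\tfrac12\Gamma+f+\e\sum_{n\ge1}\Phi_n\cos nx .
\end{equation}
Then $f$ is divisible by $\e^2$, and Bernoulli's law is the system $\Phi_n=0$, $n\ge1$. At $\e=0$,
\[
\Phi_1=\Gamma/t(q)-1,\qquad \Phi_n=\big(\Gamma n(1+q^n)-(1-q^n)\big)z_n .
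\]
The divisors $s_n(q):=t(q)n(1+q^n)-(1-q^n)$, $n\ge2$, do not vanish at $q_0$, because $n\tanh h>\tanh nh$. So the system has a unique formal solution in powers of $\e$. Its coefficients are rational functions of $q$, whose denominators are products of $2$, $1\pm q$ and the $s_n(q)$.

By induction on the order, $\Gamma$, $f$ and $\e^{1-n}z_n$ are power series in $E:=\e^2$. At $q=q_0$ one has (see Appendix \ref{app})
\begin{equation}\label{f2}
f=f_2\e^2+O(\e^4),\qquad f_2=\frac{t^2-3}{4t}\ne0 .
\end{equation}

\subsection{The reduced equations}

Put $\lambda=\im cw$ and eliminate the first component in \eqref{L}. The eigenvalue problem becomes
\begin{equation}\label{scalar}
\gamma(D_\mu\varrho-w)A^{-1}(\varrho D_\mu-w)\psi=D_\mu\tanh(HD_\mu)\psi .
\end{equation}
Let $k_j:=\mu+j$, $m_j:=k_j-w$ and $R_j:=Qq^j$, so that $\tanh(Hk_j)=(1-R_j)/(1+R_j)$. For $\psi=\sum_j(1+R_j)\psi_je^{\im jx}$, equation \eqref{scalar} reads $\sT\psi=0$, where
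\begin{equation}\label{T}
\sT_{ij}=\gamma(1+R_j)\Big[\frac{m_im_j+(m_ik_j+k_im_j)(\varrho-1)+k_ik_j(\varrho-1)^2}{A}\Big]_{i-j}-\delta_{ij}k_j(1-R_j)
\end{equation}
and $[\,\cdot\,]_n$ is the $n$-th Fourier coefficient.

From now on $(q,Q,\mu,w)$ are independent variables near the \emph{base point} $(q_0,Q_0,\umu,w_0)$. The entry $\sT_{ij}$ is $\e^{|i-j|}$ times a series in $E$. At $\e=0$ the matrix is diagonal, with entries
\[
d_j=t(q)m_j^2(1+R_j)-k_j(1-R_j).
\]
At the base point $d_j=0$ if and only if $j\in\{0,p\}$, since the eigenvalue is exactly double.

Hence for $a\in\{0,p\}$ there is a unique formal vector $\psi^{(a)}$ with $\psi^{(a)}_j=\delta_{aj}$ for $j\in\{0,p\}$ and $(\sT\psi^{(a)})_j=0$ for $j\ne0,p$. It satisfies $\psi^{(a)}_j=O(\e^{|j-a|})$. Set
\[
F_1:=(\sT\psi^{(0)})_0,\qquad F_2:=(\sT\psi^{(p)})_p,\qquad F_3:=\e^{-p}(\sT\psi^{(0)})_p .
\]
These are series in $E$ with coefficients in $\bQ(q,Q,\mu,w)$, regular at the base point. Let $\sT^{\rm top}_{ij}$ be the coefficient of $\e^{|i-j|}$ in $\sT_{ij}$. At $E=0$ the series $F_1,F_2,F_3$ reduce to $d_0$, $d_p$ and
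\begin{equation}\label{paths}
\mathfrak b:=\sum_{l=0}^{p-1}(-1)^l\sum_{0<j_1<\dots<j_l<p}\frac{\sT^{\rm top}_{p\,j_l}\cdots\sT^{\rm top}_{j_2j_1}\sT^{\rm top}_{j_10}}{d_{j_1}\cdots d_{j_l}} .
\end{equation}

\begin{lem}\label{lem:curve}
Assume $b\equiv0$. Substitute the Taylor series of $\mu(\e)$, of $w(\e):=y(\e)/c$ and of the functions \eqref{expo}. Then $\sT\psi^{(0)}=\sT\psi^{(p)}=0$. In particular $F_1=F_2=F_3=0$.
\end{lem}

\begin{proof}
At $\mu=\mu(\e)$ the matrix \eqref{2x2} is scalar. So \eqref{scalar} has two solutions, analytic in $\e$, which at $\e=0$ are $1$ and $e^{\im px}$. By uniqueness, suitable linear combinations of them have the Taylor series $\psi^{(0)}$ and $\psi^{(p)}$.
\end{proof}

\subsection{Two non-degeneracy lemmata}

\begin{lem}[Degenerate collisions are isolated]\label{lem:isolated}
Fix $q=q_0$. The system $d_0=d_p=\mathfrak b=0$ has finitely many solutions $(Q,\mu,w)\in\bC^3$ near $(Q_0,\umu,w_0)$.
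\end{lem}

\begin{proof}
Let $\sigma:=w-\mu$ and $C_j:=(1+R_j)/(1-R_j)$. Near the base point, $d_0=d_p=0$ means
\begin{equation}\label{curve}
\mu=t\sigma^2C_0,\qquad (p-\sigma)^2C_p-\sigma^2C_0=p/t .
\end{equation}
The second equation is quadratic in $\sigma$, with reduced discriminant $pC_0(pC_p-1/t)+pC_p/t$. This function of $Q$ has a simple pole at $Q=1$, because $p\coth ph>\coth h$. It is therefore not a square in $\bC(Q)$, and the curve \eqref{curve} is irreducible. It suffices to show that the rational function $\mathfrak b$ is not identically zero on it.

As $Q\to0$ one root satisfies $\sigma Q\to-p/(1-q_0^p)$, and then $\mu\sim t\sigma^2$. Along this branch
\[
\frac{d_j}{1+R_j}=-2t\sigma j+\mu\big(C_0^{-1}-C_j^{-1}\big)+O(1)=2t\sigma\Big(p\,\frac{1-q_0^j}{1-q_0^p}-j\Big)+O(1).
\]
The last bracket is positive for $0<j<p$, by strict concavity of $j\mapsto1-q_0^j$.

Since $\varrho-1=-2\e t^{-1}\cos x+O(\e^2)$, formula \eqref{T} gives $\sT^{\rm top}_{j+1,j}\sim2t\sigma^3$, while $\sT^{\rm top}_{j+n,j}=O(\sigma^4)$ for $n\ge2$. After division by $\sigma$, a step of length one thus has exact order $\sigma^2$, and a step of length $n\ge2$ is $o(\sigma^{2n})$. So the term $l=p-1$ of \eqref{paths} has exact order $\sigma^{2p+1}$, and all the others are $o(\sigma^{2p+1})$.
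\end{proof}

\begin{lem}[Rigidity]\label{lem:rigid}
Let $k\ne k'$ be nonzero complex numbers. Let $\Theta(s),\Theta'(s)\not\equiv\infty$ be hyperbolic tangents of affine functions of $s$. Assume that, for all $s$ in a nonempty open set, the equations
\[
(k-w)^2\tanh s=k\,\Theta(s),\qquad (k'-w)^2\tanh s=k'\,\Theta'(s)
\]
have a common root $w$. Then each of $\Theta,\Theta'$ is identically $0$ or $\pm\tanh s$.
\end{lem}

\begin{proof}
The difference of the equations is linear in $w$, so $w$ extends meromorphically to $\bC$. Hence $\Theta/\tanh s$ is the square of a meromorphic function. The zeros and poles of a nonconstant hyperbolic tangent are simple. Therefore either $\Theta\equiv0$, or the zeros and poles of $\Theta$ together form the set $\frac{\im\pi}2\bZ$. In the latter case $\Theta=\pm\tanh s$ or $\Theta=\pm\coth s$. The same holds for $\Theta'$.

If $\Theta=\pm\coth s$, then $k-w$ is a nonzero multiple of $\coth s$. So $w$ is not constant, which forces $\Theta'=\pm\coth s$. Then $k-k'$ is a constant multiple of $\coth s$, which is absurd.
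\end{proof}

\section{The transcendence argument}\label{sec:4}

We use the following classical results.
\begin{itemize}
\item (Hermite--Lindemann and Gelfond--Schneider, see \cite{Ba}.) Let $a\in\bC\setminus\{0\}$ with $e^a$ algebraic. Then $a$ is transcendental. If moreover $\mu$ and $e^{\mu a}$ are algebraic, then $\mu\in\bQ$.
\item (Mahler \cite{Ma}.) If $a\in\bC_\ell$ is algebraic over $\bQ$ and $0<|a|<\ell^{-1/(\ell-1)}$, then the $\ell$-adic number $\exp a$ is transcendental.
\item (Ihara--Serre--Tate, see \cite{La}.) An irreducible curve in $(\bC^*)^2$ with infinitely many torsion points has an equation $\mathsf X^{n}\mathsf Y^{n'}=\text{const}$, with $n,n'$ coprime integers.
\end{itemize}
We use the local coordinates
\[
u:=q/q_0-1,\qquad {\bf y}:=(Q/Q_0-1,\ \mu-\umu,\ w-w_0).
\]

\begin{prop}\label{prop:trans}
If $b\equiv0$, then $q_0$ is algebraic.
\end{prop}

\begin{proof}
Suppose that $q_0$ is transcendental. Let $\Bbbk:=\bQ(q_0,Q_0,\umu,w_0,h)$, and let $\tau=(\tau_1,\dots,\tau_r)$ be a transcendence basis of $\Bbbk$ with $\tau_1=q_0$. For a prime $\ell$, give $\bQ(\tau)$ the $\ell$-adic Gauss norm and extend it to an absolute value $v$ of $\bC$. Let $O_v$ be the valuation ring of the completion of $\Bbbk$; it is a complete discrete valuation ring. Any fixed nonzero number which is algebraic over $\Bbbk$ is a unit for all large $\ell$.

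\smallskip\noindent{\bf Step 1: for large $\ell$, all the divisors are units.}
For $n\ge2$ and $\ell$ odd, the polynomial
\[
(1+q)s_n(q)=(n-1)(1-q^{n+1})-(n+1)(q-q^n)
\]
is not zero modulo $\ell$. Hence $s_n(q_0)$ is a unit.

At the base point $d_j=d^-(k_j)+Q_0q_0^j\,d^+(k_j)$, where
\begin{equation}\label{dpm}
d^\pm(k):=t(k-w_0)^2\pm k .
\end{equation}
Multiply $d^-(\umu+I)+Q_0Z\,d^+(\umu+I)$ by a nonzero element of $\bZ[\tau]$, so that its coefficients become integral over $\bZ[\tau]$. Let $\mathcal N(\tau,I,Z)\in\bZ[\tau,I,Z]$ be the product of its conjugates over $\bQ(\tau)$.

If $d_j$ is not a unit, then $\mathcal N(\tau,j,\tau_1^j)\equiv0$ modulo $\ell$. For $|j|>\deg_{\tau_1}\mathcal N$ this forces $\mathcal N(\tau,j,Z)\equiv0$ identically in $Z$. Then a conjugate of the pair $(d^-,d^+)$ has a common zero modulo $v$. By \eqref{dpm}, a conjugate of $w_0$ vanishes modulo $v$, which is false for large $\ell$. The remaining $d_j$, $j\ne0,p$, are finitely many nonzero numbers, hence units as well.

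It follows that $f,F_1,F_2,F_3\in O_v[[E,u,{\bf y}]]$ for all large $\ell$.

\smallskip\noindent{\bf Step 2: a norm.}
By Lemma \ref{lem:isolated}, for some $n$ we have $({\bf y})^n\subset(d_0,d_p,\mathfrak b)+({\bf y})^{n+1}$ in $\Bbbk[[{\bf y}]]$, at $u=0$. This is a finite set of identities, so it persists modulo $v$ for large $\ell$. By Nakayama's lemma,
\[
\mathfrak A:=O_v[[E,u,{\bf y}]]/(F_1,F_2,F_3)
\]
is finite over $\mathfrak R:=O_v[[E,u]]$. It is a complete intersection of the same dimension as the regular ring $\mathfrak R$, so it is a free $\mathfrak R$-module. By \eqref{f2} we may use $(f,u)$ as coordinates of $\mathfrak R$, and $f=0$ means $E=0$.

Since $\exp(\ell Z)\in\bZ_\ell[[Z]]$, the series
\[
G:=(Q/Q_0)^\ell-\exp\big(-2\ell\,((h+f)\mu-h\umu)\big)
\]
defines an element of $\mathfrak A$. Its norm $\mathcal G(f,u)\in\mathfrak R$ belongs to $G\mathfrak A$. Both $G$ and the $F_i$ vanish on the formal curve of Lemma \ref{lem:curve}. On this curve $f=-\frac12\log(1+u)$ is not constant. Therefore
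\[
\mathcal G\big(-\tfrac12\log(1+u),u\big)=0
\]
as a series in $u$.

On the disc $|u|\le\ell^{-1/(\ell-1)}$ one has $|\log(1+u)|\le\ell^{-1/(\ell-1)}<1$. So the identity holds on this whole disc. Take $u=\varpi-1$, where $\varpi$ is a primitive $\ell$-th root of unity. Since $\log\varpi=0$, we get $\mathcal G(0,\varpi-1)=0$. Hence there is a point $(Q,\mu,w)$, with $|{\bf y}|<1$, such that
\[
d_0=d_p=\mathfrak b=0\ \text{ at }q=q_0\varpi,\qquad (Q/Q_0)^\ell=\exp a,\quad a:=-2\ell h(\mu-\umu).
\]
The fibres of $\mathfrak A$ are finite, so this is an isolated solution of the three algebraic equations. Its coordinates are therefore algebraic over $\Bbbk$.

\smallskip\noindent{\bf Step 3: conclusion.}
The derivations $\partial/\partial\tau_i$ are continuous for the Gauss norm, and extend continuously to the finite extensions of the completion. So $a':=(Q/Q_0)^\ell$ satisfies $da'/a'=da$ in a finitely generated field of characteristic zero. A logarithmic differential has at most simple poles, whereas $da$ has a multiple pole unless $a$ is constant. Hence $a$ and $a'$ are algebraic over $\bQ$. Mahler's theorem gives $a=0$. Thus $\mu=\umu$ and $(Q/Q_0)^\ell=1$.

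Consider the resultant in $w$ of $d_0$ and $d_p$, at $(q,Q,\mu)=(q_0\mathsf X,Q_0\mathsf Y,\umu)$. We have shown that, for each large $\ell$, it vanishes at a point with $\mathsf X^\ell=\mathsf Y^\ell=1$ and $\mathsf X\ne1$. By the Ihara--Serre--Tate theorem it vanishes on a curve $\mathsf X^n\mathsf Y^{n'}=1$ with $n'\ne0$. (The constant is $1$ because it is an $\ell$-th root of unity for several primes $\ell$.)

Parametrize this curve by $\mathsf X=e^{-2(s-h)}$, $\mathsf Y=e^{2(n/n')(s-h)}$, and apply Lemma \ref{lem:rigid} with $k=\umu$, $k'=\umu+p$. At $s=h$ we find that $\tanh(h\umu)$ and $\tanh(h(\umu+p))$ belong to $\{0,\pm t\}$. This is impossible, since they are positive and distinct.
\end{proof}

\begin{prop}\label{prop:alg}
If $b\equiv0$ and $q_0$ is algebraic, then $Q_0,w_0$ are algebraic, $\umu\in\bQ$, and $\mu(\e)\equiv\umu$.
\end{prop}

\begin{proof}
By Lemmata \ref{lem:curve} and \ref{lem:isolated}, $(Q_0,\umu,w_0)$ is an isolated point of a variety defined over $\overline\bQ$. So its coordinates are algebraic. Then $\umu\in\bQ$ by Gelfond--Schneider, and $h$ is transcendental by Hermite--Lindemann.

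The series $u(\e)$ solves $\log(1+u)+2f=0$. Hence $u(\e)$ and $f(\e)$ have algebraic coefficients. By Lemma \ref{lem:isolated}, the ring $\overline\bQ[[E,u,{\bf y}]]/(F_1,F_2,F_3)$ is finite over $\overline\bQ[[E,u]]$. So $Q(\e)$ and $\mu(\e)$ are algebraic over $\overline\bQ((\e))$, and by Puiseux's theorem their coefficients are algebraic. By \eqref{expo},
\[
2h\,(\mu(\e)-\umu)=-\log(Q(\e)/Q_0)-2f(\e)\mu(\e)\in\overline\bQ[[\e]].
\]
Since $h$ is transcendental, $\mu(\e)\equiv\umu$.
\end{proof}

\section{The case of a constant Floquet exponent}\label{sec:5}

This section proves the following result, which completes the proof of Theorem \ref{thm:b}.

\begin{prop}\label{prop:lock}
Let $q_0,Q_0,w_0$ be algebraic and $\umu\in\bQ$. Then $b\equiv0$ and $\mu(\e)\equiv\umu$ cannot both hold.
\end{prop}

Suppose that they do. Set $\mu=\umu$, $q=q_0(1+u)$ and $Q=Q_0(1+u)^{\umu}$. By Lemma \ref{lem:curve}, the unknown
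\[
U=\big(u,\ \Gamma-t,\ (z_n)_{n\ge2};\ \ w-w_0,\ (\psi_j^{(0)})_{j\ne0,p};\ \ (\psi_j^{(p)})_{j\ne0,p}\big)
\]
has a formal value $U^\infty(\e)=O(\e)$ which solves
\begin{equation}\label{sys}
\log(1+u)+2f=0,\ \ \Phi_n=0\ (n\ge1);\qquad (\sT\psi^{(0)})_j=0\ (j\ne p);\qquad (\sT\psi^{(p)})_j=0\ (j\ne0,p),
\end{equation}
together with the three extra equations
\begin{equation}\label{extra}
(\sT\psi^{(0)})_p=(\sT\psi^{(p)})_0=(\sT\psi^{(p)})_p=0 .
\end{equation}
Here $f,\Phi_n,\sT$ are the functions of $(\e,U)$ given by \eqref{Phi} and \eqref{T}.

The Jacobian of \eqref{sys} is block triangular for the indicated splitting. It is invertible at the origin, since $\partial_wd_0\ne0$ there. Hence the coefficients of $U^\infty$ lie in a number field $\bK$. The series $u=-2f_2\e^2+\cdots$ and $w=w_0+w_2\e^2+\cdots$ are even. We take $\bK$ Galois over $\bQ$, and large enough to contain the finitely many algebraic numbers introduced below.

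The \emph{truncation of order $n$} of \eqref{sys}--\eqref{extra} is defined as follows. We cut the logarithm after degree $n$. We discard the unknowns and equations whose index exceeds in modulus a cutoff $n'\in[n+p,2n]$. The series $U^\infty$ solves this truncation modulo $\e^n$.

\subsection{Resonances modulo a prime}

In this subsection all the divisors are evaluated at the base point. Thus $d_j=d(k_j,R_j)$ and $s_n=s(n,q_0^n)$, where
\[
d(k,R):=d^-(k)+R\,d^+(k),\qquad s(k,R):=(tk-1)+R\,(tk+1).
\]
Let $\sJ$ be either $\sT$ or the Jacobian of the Stokes equations. Expand it along $U^\infty$ as $\sJ_0+\e\sJ_1+\e^2\sJ_2+\cdots$. Outside a fixed finite block, $\sJ_0$ is diagonal, $\sJ_1$ has only the bands $\pm1$, and $\sJ_2$ has only the bands $0,\pm2$. Define
\begin{equation}\label{aj}
a_j:=(\sJ_2)_{jj}-\sum_\pm\frac{(\sJ_1)_{j,j\pm1}(\sJ_1)_{j\pm1,j}}{(\sJ_0)_{j\pm1,j\pm1}} .
\end{equation}

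\noindent{\bf Special wave numbers.}
For $\sJ=\sT$ we have $a_j=a(k_j,R_j)$, where $a(k,R)\prod_\pm d(k\pm1,Rq_0^{\pm1})$ is a polynomial. The curve $d=0$ is the graph of $R(k):=-d^-(k)/d^+(k)$. As $k\to\infty$ on it, $R\to-1$ and
\[
d(k+i,Rq_0^i)\sim t(1-q_0^i)k^2\quad(i\ne0),\qquad a(k,R)\sim2f_2t\,k^3 .
\]
Indeed, the variation $R(1+u)^k=R(1-2f_2k\e^2+\cdots)$ contributes $-2f_2kR\,d^+(k)$ to $a$, and by \eqref{T} all the other terms are $O(k^2)$. Taking a resultant in $R$, we obtain a polynomial $0\ne\Pi\in\bK[k]$ with
\begin{equation}\label{Pi}
\Pi\in\Big(d(k,R),\ \ a(k,R)\prod_{0<|i|\le2}d(k+i,Rq_0^i)\Big)\subset\bK[k,R].
\end{equation}

Let $k_*$ run over the roots of $(k-\umu)\Pi(k)$ with $R(k_*)\ne0,\infty$. Let $\cE$ be the set of the \emph{nonzero} numbers $k_*+i$, $i\in\bZ$, such that $d(k_*+i,R(k_*)q_0^i)=0$. It is finite because $0<q_0<1$, and it contains $\umu$ and $\umu+p$. Consider
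\begin{equation}\label{PE}
P_\cE(u,w):=\prod_{k\in\cE}\Big[t(q)(k-w)^2\big(1+R(k)(1+u)^k\big)-k\big(1-R(k)(1+u)^k\big)\Big]\in\bK[[u]][w].
\end{equation}
Its leading coefficient is a unit, since $R(k)\ne-1$ for $k\ne0$.

\begin{lem}\label{lem:disc}
The series $\Disc_wP_\cE\in\bK[[u]]$ has a finite order $n_*$.
\end{lem}

\begin{proof}
Each factor has a nonzero discriminant. Suppose that the factors of $k\ne k'$ have zero resultant. Put $q=e^{-2s}$. Lemma \ref{lem:rigid} applies, with affine functions of slopes $k$ and $k'$. It gives $\{k,k'\}=\{1,-1\}$, $\Theta=k\tanh s$ and $\Theta'=k'\tanh s$. At $u=0$ we obtain $(1-w_0)^2=(1+w_0)^2=1$, which contradicts $w_0\ne0$.
\end{proof}

We now fix, in this order, the constants
\begin{equation}\label{const}
m:=6|\cE|+1,\qquad\kappa:=m+1+\sqrt2,\qquad L>\kappa(n_*+1)+m+4,\qquad C>52\,m\kappa(n_*+1),
\end{equation}
with $L,C$ integers. Then we take a large prime $\ell$ and set
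\[
N:=C\ell .
\]
Let $v$ be a place of $\bK$ over $\ell$, with $|\ell|=1/\ell$. Let $O_v$ be the ring of integers of the completion; its maximal ideal is $\ell O_v$. All the implied constants are independent of $\ell$.

A Stokes index $n\ge2$ is \emph{resonant} if $|s_n|<1$, and an index $j$ of $\sT$ is \emph{resonant} if $|d_j|<1$. A resonant index is \emph{regular} if its coefficient \eqref{aj} is a unit and the indices at distance $1$ and $2$ from it are not resonant.

\begin{lem}[Choice of the prime]\label{lem:primes}
There are a constant $V_0\geq1$ and infinitely many $(\ell,v)$ such that the following holds for the indices of modulus at most $2N$.
\begin{itemize}
\item[(i)] Apart from $j=0,p$, no index of modulus at most $2\ell^{0.45}$ is resonant.
\item[(ii)] There are $O(\sqrt n)$ resonant indices of modulus at most $n$.
\item[(iii)] Every resonant Stokes index is regular.
\item[(iv)] Let $\cS$ be the set of the resonant $j$ such that $k_j$ is congruent to an element of $\cE$. Then $0,p\in\cS$, and the $k_j$, $j\in\cS$, are pairwise incongruent. Every other resonant $j$ is regular and has distance greater than $L$ from $\cS$.
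\item[(v)] If $j\ne0,p$ and $|d_j|<\ell^{-V_0}$, then $|a_j|,|d_{j\pm1}|,|d_{j\pm2}|\ge\ell^{-V_0}$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{lem:app}, property (iii) holds for a set of primes of positive density. After its denominator is cleared, a nonzero divisor of index $j$ is an algebraic integer of norm $e^{O(|j|)}$. It therefore has $O(|j|)$ prime factors. So (i) fails for only $O(\mathsf X^{0.9})$ primes $\ell\le\mathsf X$. We show that the other properties then hold for all large $\ell$.

(ii) The polynomials $d^\pm$ are coprime modulo $v$. So at a resonant $j$ both $d^\pm(k_j)$ are units, and $R_j\equiv R(k_j)$. If $j$ and $j+i\ell$ are resonant, then $q_0^{i\ell}\equiv1$, and hence $q_0^i\equiv1$. Since $i$ is bounded, $i=0$. Thus each class modulo $\ell$ contains at most one resonant index.

If $j$ and $j+i$ are resonant and $\ell\nmid i$, then $k_j$ solves $q_0^iR(k)\equiv R(k+i)$. This equation has degree at most four. It is not an identity, because the zero set of $d^-$ is not invariant under translation by $i$. So each difference $i$ occurs at most four times, which gives (ii). The same proof applies to $s$.

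(iv) No resonant $j$ has $k_j\equiv0$. Otherwise $R_j\equiv-1$. But then $R_j=q_0^{k_j}=(q_0^{k_j/\ell})^\ell$, and $q_0^{k_j/\ell}$ ranges in a fixed finite set of positive elements of $\bK$. None of them is congruent to $-1$ for large $\ell$.

Hence a resonant $j$ with $\Pi(k_j)\equiv0$ lies in $\cS$. If instead $\Pi(k_j)$ is a unit, then $j$ is regular by \eqref{Pi}. Finally let $j\in\cS$, $k_j\equiv k\in\cE$, and let $j+i$ be resonant with $|i|\le L$. The number $d(k+i,R(k)q_0^i)$ belongs to a fixed finite set and vanishes modulo $v$. So it is zero, and $j+i\in\cS$.

(v) By (i), $|j|$ is large, so $\Pi(k_j)\ne0$. This number has bounded denominator and conjugates of size $\ell^{O(1)}$. Hence $|\Pi(k_j)|\ge\ell^{-V_0}$ for a suitable $V_0$, and we conclude by \eqref{Pi}.
\end{proof}

From now on $(\ell,v)$ is as in Lemma \ref{lem:primes}. By (ii) we may choose all the cutoffs so that the extreme indices are not resonant.

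We shall use twice the following observation. Consider a matrix $\sJ_0+\e\sJ_1+\e^2\sJ_2+O(|\e|^3)$. Let $\mathcal I$ be a set of resonant indices other than $0,p$, at mutual distance at least $3$, whose neighbours are indices of the matrix. Assume that, on the complement of $\mathcal I$, the inverse of $\sJ_0$ has norm at most $1/\theta$, where $|\e|<\theta\le1$. By the Neumann series, the Schur complement on $\mathcal I$ is
\begin{equation}\label{schur}
\operatorname{diag}\big((\sJ_0)_{jj}+\e^2a_j\big)_{j\in\mathcal I}+O(|\e|^3\theta^{-2}).
\end{equation}

\subsection{Continuation across the resonances}

For a series $F=\sum F_n\e^n$ over $\bC_\ell$, let $|F|_r:=\max|F_n|r^n$. This Gauss norm is multiplicative and extends to meromorphic functions. We denote by $\mathbb F_r$ the resulting complete valued field. Let $\cO_r$ be the ring of the functions analytic on $|\e|\le r$ with $|F|_r\le1$.

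Jensen's formula says that $\log|F|_r$ is a piecewise linear function of $\log r$, whose slope is the number of zeros minus the number of poles in the disc. We write $U^{[n]}$ for the Taylor polynomial of $U^\infty$ of degree less than $n$.

\begin{prop}\label{prop:cont}
Let $r_\bullet:=\ell^{-5/(6m)}$. There is a vector $\widehat U$ over $\mathbb F_{r_\bullet}$, with $|\widehat U-U^{[L]}|\le r_\bullet^L$, which solves the truncation of order $N$ of \eqref{sys} and \eqref{extra} up to an error $\ell^{-N/(12m)+O(1)}$.
\end{prop}

We multiply the first equation of \eqref{sys} by $\ell$, and discard in all the equations the monomials of total degree greater than $N$ in $(\e,U)$. Since $N<\ell^2$, all the truncated equations become polynomials over $O_v$. These changes are harmless for Proposition \ref{prop:cont}.

Put $n_0:=\lfloor\ell^{0.45}\rfloor$. By Lemma \ref{lem:primes}(i) and $n_0<\ell$, the polynomial $U^{[n_0]}$ has coefficients in $O_v$.

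\begin{lem}\label{lem:decay}
For $i=1,2$, let $g_i$ be meromorphic on $|\e|\le r$, with $|g_i|_r\le1$, a zero of order $n_i\geq1$ at the origin, and at most $n_i/4$ poles. If $F\in\cO_r[g_1,g_2]$ vanishes to order $n$ at the origin, then $|F|_{r'}\le(r'/r)^{n/2}$ for $r'\le r$.
\end{lem}

\begin{proof}
By Jensen's formula, the terms of $F$ containing a monomial $g_1^{i_1}g_2^{i_2}$ with $i_1n_1+i_2n_2\ge n$ satisfy the bound. The sum of the other terms vanishes to order $n$, has at most $n/2$ poles, and has norm at most $1$ at radius $r$. So it satisfies the bound too.
\end{proof}

We call \emph{weight} of order $n$ on the disc of radius $r$ a function $g=(\e/e)^n/G$, where $e\in\bC_\ell$, $|e|=r$, $G\in\cO_r$, $G(0)\ne0$ and $|G|_r=1$.

\begin{lem}[Iterative step]\label{lem:step}
Let $r=\ell^{-\delta}$, with $\delta\in(0,1)$ a fixed rational number. Let $g$ be a weight of order $n$ on the disc of radius $r$, with $P$ poles. Let $U_1$ have entries in $\cO_r[g]$ and satisfy $U_1\equiv U^\infty$ modulo $\e^{kn}$. Assume that $n_0\le kn\le N'\le N$ and that
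\[
P':=kP+\sqrt{N'}=o(kn)\qquad\text{as }\ell\to\infty .
\]
Then there are a weight $g'$ of order $kn$ on the disc of radius $r^2$, with $O(P')$ poles, and a vector $U_2$ with entries in $\cO_{r^2}[g,g']$, such that $U_2\equiv U^\infty$ modulo $\e^{N'}$.
\end{lem}

\begin{proof}
Let $\Psi=0$ be the truncation of order $N'$ of \eqref{sys}. Let $\sJ:=D\Psi(U_1)$ and $\Delta:=\det\sJ\in\cO_r[g]$.

\smallskip\noindent{\bf Step 1: lower bound for $\Delta$.}
Let $\theta:=\ell^{-V_0}$ and $\rho:=\theta^3/\ell$. By Lemma \ref{lem:decay} applied to $U_1-U^{[n_0]}$, we have $|U_1-U^{[3]}|_\rho\le\rho^3$. So \eqref{schur} applies at radius $\rho$ to each of the three diagonal blocks of $\sJ$, once the factor $\ell$ is removed from the first row. We take for $\mathcal I$ the indices whose divisor is nonzero and smaller than $\theta$.

By Lemma \ref{lem:primes}(iii),(v), the diagonal entries in \eqref{schur} have Gauss norm at least $\rho^2\theta$, which dominates the error. Hence the inverse of each block has norm $\ell^{O(1)}$. By Lemma \ref{lem:primes}(ii), each block has a principal minor which is a unit, obtained by deleting $O(\sqrt{N'})$ indices. The Schur complement on the deleted indices then gives
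\[
|\Delta|_\rho\ge\ell^{-O(\sqrt{N'})}.
\]

\noindent{\bf Step 2: the new weight.}
Write $\Delta=\widetilde\Delta+g^kF$, where $\widetilde\Delta$ has degree less than $k$ in $g$ and $F\in\cO_r[g]$. Since $|g^k|_\rho\le(\rho/r)^{k(n-P)}$, we have $|\widetilde\Delta|_\rho=|\Delta|_\rho$. Also $|G|_\rho\ge(\rho/r)^P$. Thus $G':=(G^k\widetilde\Delta)^2\in\cO_r$ satisfies $G'(0)\ne0$ and
\[
|G'|_{r^2}\ge|G'|_\rho\ge\ell^{-O(P')}.
\]
By Jensen's formula between $r^2$ and $r$, the function $G'$ has $O(P')$ zeros in $|\e|\le r^2$. Moreover $\widetilde g:=(\e/e)^{kn}/G'$ satisfies $|\widetilde g|_{r^2}\le r^{kn}\ell^{O(P')}\le1$. So $\widetilde g$ is a weight $g'$ on the disc of radius $r^2$, times a constant of modulus at most one. Note that
\begin{equation}\label{gD}
g^k/\Delta^2=\widetilde g\,G^k\,\big(1+\widetilde g\,G^k\widetilde\Delta F\big)^{-2}.
\end{equation}

\noindent{\bf Step 3: Hensel's argument.}
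An element of $\cO_r[g]$ which vanishes to order $kn$ lies in $g^k\cO_r[g]$. Indeed its part of degree less than $k$, multiplied by $G^k$, belongs to $(\e/e)^{kn}\cO_r$. In particular the entries of $\Psi(U_1)$ lie in $g^k\cO_r[g]$.

We have $\Psi(U_1+\Delta V)=\Psi(U_1)+\Delta\sJ V+\Delta^2\mathcal R(V)$, where $\mathcal R$ is a polynomial over $\cO_r[g]$, at least quadratic in $V$. This expression vanishes if
\[
V=-\operatorname{adj}(\sJ)\big(\Psi(U_1)/\Delta^2+\mathcal R(V)\big).
\]
By \eqref{gD}, iteration gives a solution $V$ which is a formal series in $\widetilde g$, without constant term and with coefficients in $\cO_r[g]$. Since $\Delta(0)\neq0$, we have $U_1+\Delta V\equiv U^\infty$ modulo $\e^{N'}$. Cutting the series gives $U_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
Let $r_0:=\ell^{-1/(6m)}$. Apply Lemma \ref{lem:step} at radius $r_0$, with $g=\e/e$, $k=n_0$, $U_1=U^{[n_0]}$ and $N'=\lfloor\ell^{3/4}\rfloor$. We obtain a weight $g_1$ of order $n_0$ with $O(\ell^{3/8})$ poles, and an approximation of order $\lfloor\ell^{3/4}\rfloor$ in $\cO_{r_0^2}[g_1]$.

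Apply the lemma again at radius $r_0^2$, with $g=g_1$, $k=\lfloor\ell^{3/4}/n_0\rfloor$ and $N'=N$. Now $P'=O(\ell^{0.675})=o(\ell^{3/4})$. We obtain a weight $g_2$ and a vector $\widehat U$ with entries in $\cO_{r_0^4}[g_1,g_2]$, such that $\widehat U\equiv U^\infty$ modulo $\e^N$.

All the truncated equations, \emph{including} \eqref{extra}, evaluated at $\widehat U$ belong to this ring and vanish to order $N$. By Lemma \ref{lem:decay} their norm at $r_\bullet=r_0^5$ is at most $r_0^{N/2}$. In the same way $|\widehat U-U^{[n_0]}|_{r_\bullet}\le r_0^{n_0/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lock}}

We work with the truncation of order $N$. Introduce new variables $\xi,\zeta$ by
\begin{equation}\label{horn}
u=u^{[L]}(\e)+\e^m\xi,\qquad w=w_0+w_2\e^2+\e^3\zeta,
\end{equation}
and the complete local rings
\[
\cB_0:=O_v[[\e,\upsilon,\xi]]/(\e^m\upsilon-\ell),\qquad\cB:=\cB_0[[\zeta]].
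\]
Their elements are analytic and bounded by $1$ for $\ell^{-1/m}<|\e|<1$ and $|\xi|,|\zeta|<1$. In Steps 1--3, $O(\e^n)$ denotes an element of $\e^n\cB$. Every resonant divisor is $O(\e^m)$.

\smallskip\noindent{\bf Step 1: the Stokes wave.}
Take the solution $(\Gamma,z)$ of Section \ref{sec:stokes}, with $q$ free, and keep its terms of degree less than $L$ in $\e$. This approximation has coefficients in $O_v[[u]]$ and gives $\Phi_n=O(\e^L)$. By Lemma \ref{lem:primes}(iii) and \eqref{schur}, the Jacobian in $(\Gamma,z)$ has an inverse which is $O(\e^{-2})$. Hensel's lemma gives an exact solution over $\cB_0$, which differs from the approximation by $O(\e^{L-2})$. We insert it in $f$ and in $\sT$.

\smallskip\noindent{\bf Step 2: a discriminant.}
By Lemma \ref{lem:primes}(iv) and \eqref{schur}, the restriction of $\sT$ to the indices outside $\cS$ has an inverse which is $O(\e^{-2})$. The off-diagonal entries of $\sT$ are $O(\e)$. So the Schur complement $\mathsf S$ of $\sT$ on $\cS$ has entries in $\cB$.

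We compare it with a local model. Let $\sT'$ be the matrix \eqref{T} built with the approximate Stokes wave of Step 1. Its entries lie in $\e^{|i-j|}O_v[[\e,u,w-w_0]]$, and $\sT=\sT'+O(\e^{L-2})$. Restrict $\sT'$ to the indices at distance at most $L$ from $\cS$, and let $\mathsf S'$ be its Schur complement on $\cS$. No resonant index is eliminated here. So $\mathsf S'$ has entries in $O_v[[\e,u,w-w_0]]$.

The vectors $\psi$ produced by this elimination satisfy $\psi_j=O(\e^{\operatorname{dist}(j,\cS)})$. Extended by zero, they give $\sT\psi=O(\e^{L-2})$ outside $\cS$. Correcting them by $O(\e^{L-4})$, we find
\[
\mathsf S=\mathsf S'+O(\e^{L-4}).
\]

At $\e=0$ we have $\det\mathsf S'=\prod_{j\in\cS}d_j(u,w)$. By Weierstrass preparation, $\det\mathsf S'$ is a unit times a distinguished polynomial $W$ in $w-w_0$ over $O_v[[\e,u]]$, of degree at most $2|\cE|$. Modulo $(\ell,\e,u^{n_*+1})$, the polynomial $W$ divides \eqref{PE}. By Lemma \ref{lem:disc},
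\begin{equation}\label{unit}
\text{for some }n\le n_*,\text{ the coefficient of }\e^0u^n\text{ in }\Disc_wW\text{ is a unit.}
\end{equation}

Substitute \eqref{horn} in $W$. For $\xi=0$ and modulo $\ell$, we get a polynomial in $\zeta$ with leading coefficient $\e^{3\deg W}$. Let $\e^\alpha$ be the largest power of $\e$ which divides it, so that $\alpha<m$. The terms containing $\ell$ or $\xi$ are $O(\e^m)$. Hence $\e^{-\alpha}W\in\cB$, and it is not zero modulo $(\e,\upsilon,\xi)$.

So $\e^{-\alpha}\det\mathsf S$ and $\e^{-\alpha}\det\mathsf S'$ are units times distinguished polynomials $\mathcal P,\mathcal P'\in\cB_0[\zeta]$. By uniqueness of the preparation, they are congruent modulo $\e^{L-4-m}$. Define
\[
\mathfrak D:=\Disc_\zeta\mathcal P=\Disc_\zeta\mathcal P'+O(\e^{L-4-m}),
\]
with the value $1$ if the degree is at most one. At any point, the roots of $\mathcal P'$ correspond through \eqref{horn} to some of the roots of $W$. All the differences of roots of $W$ have modulus at most one. Therefore, pointwise,
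\begin{equation}\label{DW}
|\Disc_\zeta\mathcal P'|\ge|\Disc_wW| .
\end{equation}

\noindent{\bf Step 3: the branch of fixed depth.}
Let $\mathfrak l(u)$ be the sum of the terms of the truncated logarithm whose degree is divisible by $\ell$. As $f_2$ is a unit, $|u|=|\e|^2$ and $|\mathfrak l(u)|=\ell|\e|^{2\ell}$. The first equation of \eqref{sys} reads
\begin{equation}\label{leaf}
\e^m\xi\,(1+O(\e))+O(\e^{L-2})+\mathfrak l(u)=0 .
\end{equation}
Set $r(\varkappa):=\ell^{-1/(2\ell-\varkappa)}$, so that $\ell\,r(\varkappa)^{2\ell}=r(\varkappa)^\varkappa$. On the annulus $r_\bullet\le|\e|\le r(m+1)$ we have $|\e^{-m}\mathfrak l(u)|\le|\e|$. By contraction, \eqref{leaf} has a solution $\xi(\e)$ which is analytic on this annulus, with $|\xi|\le|\e|$. Then
\[
\mathfrak d(\e):=\mathfrak D(\e,\xi(\e))
\]
is analytic and bounded by $1$ on the annulus.

\smallskip\noindent{\bf Step 4: upper bound at the inner radius.}
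The vector $\widehat U$ of Proposition \ref{prop:cont} defines through \eqref{horn} elements $\widehat\xi,\widehat\zeta\in\mathbb F_{r_\bullet}$ of modulus less than one. Call \emph{negligible} a quantity bounded by $\ell^{-N/(12m)+O(1)}$. Fixed powers of $r_\bullet$ are $\ell^{O(1)}$, so they do not affect this notion.

By the bound on the inverse Jacobian, the Stokes components of $\widehat U$ differ negligibly from the solution of Step 1 at $\widehat\xi$. By \eqref{leaf}, $\widehat\xi-\xi(\e)$ is negligible. Hence, at $(\xi(\e),\widehat\zeta)$, the vectors $\sT\widehat\psi^{(0)}$ and $\sT\widehat\psi^{(p)}$ are negligible. The same is true of $\mathsf S$ applied to the restrictions of $\widehat\psi^{(0)},\widehat\psi^{(p)}$ to $\cS$.

These two restrictions have norm one, and their components $0,p$ form the identity matrix. So, after a unimodular change of basis, two columns of $\mathsf S$ are negligible. Thus both $\det\mathsf S$ and $\partial_\zeta\det\mathsf S$ are negligible, and so are $\mathcal P(\widehat\zeta)$ and $\partial_\zeta\mathcal P(\widehat\zeta)$. The discriminant belongs to the ideal generated by $\mathcal P$ and $\partial_\zeta\mathcal P$. For large $\ell$ we conclude that
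\begin{equation}\label{upper}
|\mathfrak d|_{r_\bullet}\le\ell^{-N/(13m)} .
\end{equation}

\noindent{\bf Step 5: lower bound near the outer radius.}
Let $r:=r(\kappa)$, which lies between $r_\bullet$ and $r(m+1)$. Since $L-2>\kappa$, equation \eqref{leaf} shows that $\eta:=\e^m\xi(\e)$ has norm exactly $r^\kappa$. Expand
\[
\Disc_wW(\e,u^{[L]}+\eta)=\sum c_{ij}\e^i\eta^j,\qquad c_{ij}\in O_v .
\]
The terms with a unit coefficient have pairwise distinct norms, because $\kappa$ is irrational. By \eqref{unit}, one of them has norm at least $r^{\kappa n_*}$. The other terms have norm at most $1/\ell<r^{\kappa n_*}$. So the sum has norm at least $r^{\kappa n_*}$. By \eqref{DW} and \eqref{const},
\begin{equation}\label{lower}
|\mathfrak d|_{r(\kappa)}\ge r(\kappa)^{\kappa n_*}\ge\ell^{-\kappa n_*/\ell}.
\end{equation}

\noindent{\bf Step 6: conclusion.}
The function $\delta\mapsto-\log_\ell|\mathfrak d|_{\ell^{-\delta}}$ is concave and nonnegative on the interval $[\frac1{2\ell-m-1},\frac5{6m}]$, whose length is less than one. By \eqref{upper}, its value at $\delta=\frac1{2\ell-\kappa}$ is at least
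\[
\frac N{13m}\Big(\frac1{2\ell-\kappa}-\frac1{2\ell-m-1}\Big)\ge\frac{C}{52\,m\,\ell}.
\]
By \eqref{lower}, this value is at most $\kappa n_*/\ell$. This contradicts the choice of $C$ in \eqref{const}. \qed

\section{Simultaneous existence of all the isolas}\label{sec:6}

We now let $p$ vary. Let $I$ be a compact interval, containing $0$ in its interior, on which the Stokes wave is smooth, depends analytically on $\e$, and satisfies $\varrho>0$ and $A>0$.

\begin{prop}\label{prop:unif}
There is $p_*$ such that, for each $p\ge p_*$, there is a real analytic function $\widetilde b_p\not\equiv0$ on $I$ with the following property. If $\widetilde b_p(\e)\ne0$, the spectrum of $\cL_\e$ contains the $p$-th isola. It lies within $O(1/p)$ of $\im c\,(ap^2/4+a')$, where $a>0$ and $a'$ are analytic functions of $\e$, independent of $p$.
\end{prop}

\begin{proof}
{\bf Step 1: reduction to Hill's form.}
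Write \eqref{scalar} for $e^{\im\mu x}\psi$ and multiply it by $\varrho$. Let $\Lambda:=\langle1/\varrho\rangle$, and define an odd diffeomorphism $\vartheta$ of the circle by $d\vartheta=dx/(\Lambda\varrho)$. Write $k\tanh(Hk)=k+g(k)$. For $e^{\im\mu x}\psi=e^{\im w\Lambda\vartheta}\varphi$ we obtain
\[
\big(D_\vartheta BD_\vartheta-\Lambda^{-1}D_\vartheta-w\big)\varphi=e^{-\im w\Lambda\vartheta}\varrho\,g(D)\,e^{\im w\Lambda\vartheta}\varphi,\qquad B:=\frac{\gamma\varrho}{\Lambda^2A}.
\]
Remove the first order term by the factor $e^{\im\chi}$, where $\chi$ is odd and $\chi_\vartheta=1/(2\Lambda B)$. Then apply the unitary Liouville transformation $dz=\sqrt{a/B}\,d\vartheta$, where $a>0$ is chosen to preserve the period. The operator becomes
\[
aD_z^2+V(z)-w-\mathcal R,
\]
where $V$ is smooth, real and even, and $\mathcal R$ is the conjugate of $\varrho\,g(D)$. It acts on functions of Floquet exponent $\mu-w\Lambda-\bar\chi$, where $\bar\chi$ is the mean of $\chi_\vartheta$. Let $a'$ be the mean of $V$, and put
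\[
w=ap^2/4+a'+\omega,\qquad\mu-w\Lambda-\bar\chi=-p/2+\delta/p .
\]
We take $\e\in I$, and $(\omega,\delta)$ in a small fixed complex bidisc.

\smallskip\noindent{\bf Step 2: the $2\times2$ matrix.}
In the basis $e_j=e^{\im(j-p/2+\delta/p)z}$, the operator $aD_z^2+a'-w$ has the eigenvalues
\[
aj(j-p)+a(2j-p)\delta/p+a\delta^2/p^2-\omega .
\]
For $j\ne0,p$ their modulus is comparable to $|j(j-p)|\ge p-1$.

For $|j|\le p^{3/2}$ we have $\|\mathcal Re_j\|=O(p^{-\infty})$. Indeed, the function of $x$ corresponding to $e_j$ has a phase whose derivative is at least $c_0p^2$, with $c_0>0$. By non-stationary phase, its Fourier coefficients of frequency $k\le c_0p^2/2$ are $O((p^2+|k|)^{-\infty})$. For larger $k$, the symbol $g(k)$ is exponentially small.

On the modes $|j|>p^{3/2}$ we use $\|\mathcal R\varphi\|\lesssim\|\varphi\|_{H^1}+p^2\|\varphi\|$; there the eigenvalues are comparable to $j^2$. Altogether, $V-a'-\mathcal R$ composed with the inverse of the diagonal part on the modes $j\ne0,p$ has norm $O(1/p)$. The Fourier coefficients of $V$ decay rapidly. So the Schur complement on $e_0,e_p$ is
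\[
M=\begin{pmatrix}-a\delta-\omega&0\\0&a\delta-\omega\end{pmatrix}+O(1/p),
\]
uniformly in $\e\in I$. It is holomorphic in $(\omega,\delta)$ and real analytic in $\e$. For real parameters it is real and symmetric, by self-adjointness and the symmetry $\varphi\mapsto\overline{\varphi(-z)}$.

\smallskip\noindent{\bf Step 3: the index.}
For large $p$, the diagonal entries of $M$ vanish together at a unique real point $(\omega_c,\delta_c)=O(1/p)$, which depends analytically on $\e$. At $\e=0$ this point is the $p$-th collision. Let $\widetilde b_p(\e)$ be the off-diagonal entry there.

If $\widetilde b_p\equiv0$, then for all small $\e$ the operator $\cL_{\mu,\e}$ has a two-dimensional eigenspace near the collision, for some $\mu$ near $\umu$. The matrix \eqref{2x2} is then scalar, so $b\equiv0$. This is excluded by Theorem \ref{thm:b}.

If $\widetilde b_p(\e)\ne0$, put
\[
\delta=\delta_c+\widetilde b_p\,\mathsf d,\qquad\omega=\omega_c+\widetilde b_p\big(\mathsf w-\mathsf d/(p\Lambda)\big).
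\]
Then $\mu$ is real exactly when $\mathsf w$ is real. On bounded sets, the equation $\det M=0$ becomes
\[
\mathsf w^2-a^2\mathsf d^2=1+O(1/p),
\]
with a holomorphic remainder which is real for real arguments. Take the real part of this equation, and its imaginary part divided by $\operatorname{Im}\mathsf d$. By the implicit function theorem, the solutions with real $\mathsf w$ include a closed analytic curve near the ellipse $\mathsf w^2+a^2(\operatorname{Im}\mathsf d)^2=1$, $\operatorname{Re}\mathsf d=0$. On this curve $\lambda=\im cw$ has real part $c\,\widetilde b_p\operatorname{Im}\mathsf d/(p\Lambda)$, so it describes an isola.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Apply Proposition \ref{prop:unif} on a small interval $I$. Let $\mathcal Z_h$ be the union of the finite zero sets of the $\widetilde b_p$, $p\ge p_*$. The finitely many isolas with $p<p_*$ exist for all small $\e>0$, by part (i). For $p_*$ large and $\e_*(h)$ small, the locations of the isolas show that they are pairwise disjoint.
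\end{proof}

\appendix
\section{Resonances of the Stokes wave}\label{app}

Put $\tau:=t^2$. At $q=q_0$ write $Y-f=\e\cos x+\e^2y_2\cos2x+\cdots$ and $\Gamma=t+\Gamma_2\e^2+\cdots$. The harmonics $0,2,1$ of \eqref{Phi} give respectively
\[
f_2=\frac{\tau-3}{4t},\qquad y_2=\frac{3+\tau}{4t^3},\qquad\Gamma_2=\frac{(3+\tau)^2}{8t^3}.
\]
Along the branch $H=h+f$ we therefore have $\gamma=t+\gamma_2\e^2+\cdots$, with
\[
\gamma_2=\Gamma_2+(3-\tau)f_2=\frac{9-12\tau+13\tau^2-2\tau^3}{8t^3}.
\]

\begin{lem}\label{lem:app}
In the setting of Section \ref{sec:5}, property (iii) of Lemma \ref{lem:primes} holds at some place $v$ over $\ell$, for a set of primes $\ell$ of positive density.
\end{lem}

\begin{proof}
{\bf Step 1: the neighbours.}
The curve $s(n,R)=0$ is $R=R(n):=(1-nt)/(1+nt)$. On it
\[
s(n\pm1,Rq_0^{\pm1})=\frac{\pm2t^3n(n\pm1)}{(1\pm t)(1+nt)},\qquad s(n\pm2,Rq_0^{\pm2})=\frac{\pm4t^3(n\pm1)^2}{(1\pm t)^2(1+nt)} .
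\]
At a resonant $n$ the numbers $1\pm nt$ are units. The equation $s(n,q_0^n)=0$ holds exactly for $n=0,\pm1$. As in the proof of Lemma \ref{lem:primes}(ii), no resonant $n\in[2,2N]$ is then congruent to $0,\pm1$ modulo $\ell$. Hence $n\pm1$ and $n\pm2$ are not resonant.

\smallskip\noindent{\bf Step 2: the coefficient $a_n$.}
The derivative of the left side of \eqref{Phi} with respect to $Y-f$ is $J\mathcal M$, where
\[
\mathcal M:=\gamma\varrho^2(X'K+Y'\partial_x)-1 .
\]
On the curve $s=0$, the factor $J=1+O(\e)$ does not change \eqref{aj}, while passing to the unknown $z_n$ multiplies it by $1-R$. On this curve the symbols of $K$ are
\[
K_n=t^{-1}-\e^2f_2(\tau^{-1}-n^2)+\cdots,\qquad K_{n\pm1}=(1\pm n\tau)/t+\cdots .
\]
Moreover $\gamma\varrho^2X'=t-3\e\cos x+O(\e^2)$, with mean $\gamma\big(1+\e^2(3-\tau)/\tau\big)+O(\e^4)$, and $\gamma\varrho^2Y'=-t\e\sin x+O(\e^2)$ is odd. To leading order,
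\[
\mathcal M_{n\pm1,n\pm1}=\pm n\tau,\qquad\mathcal M_{n\pm1,n}=-\e\,\frac{3\pm n\tau}{2t},\qquad\mathcal M_{n,n\pm1}=-\e\,\frac{3-\tau\pm2n\tau}{2t}.
\]
Therefore
\[
\frac{a_n}{1-R}=\frac{\gamma_2}t+\frac{3-\tau}\tau+\frac{3-\tau}4\Big(\frac1\tau-n^2\Big)-\frac{9-\tau}{2\tau}=\frac{3-\tau}4(\nu^2-n^2),
\]
where
\begin{equation}\label{nu}
\nu^2:=\frac{9-18\tau+7\tau^2-2\tau^3}{2\tau^2(3-\tau)} .
\end{equation}
So a resonant $n$ is regular unless $n\equiv\pm\nu$. Since $R(-n)=1/R(n)$, a place violating (iii) admits an integer $n$ with
\begin{equation}\label{bad}
2\le|n|\le2C\ell,\qquad n\equiv\nu,\qquad q_0^n\equiv R(\nu)\pmod v .
\end{equation}

\noindent{\bf Step 3: choice of a Frobenius element.}
By Chebotarev's theorem, it suffices to find $\phi\in\operatorname{Gal}(\bK/\bQ)$ such that only finitely many places with Frobenius $\phi$ satisfy \eqref{bad}. If $\nu\notin\bQ$, any $\phi$ with $\phi(\nu)\ne\nu$ will do.

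Let $\nu=\mathsf a/\mathsf b\ge0$ be rational, in lowest terms. We include in $\bK$ the $\mathsf b$-th roots of unity and $q_0^{1/\mathsf b}$. Suppose that no $\phi$ has the required property.

In \eqref{bad} we have $\mathsf bn=\mathsf a+i\ell$ with $i$ bounded. So, for each $\phi$, some value $i(\phi)$ occurs at infinitely many places. It is not zero, because $s(n,q_0^n)\ne0$ for a fixed $|n|\ge2$. A congruence which holds at infinitely many places is an equality. Hence
\begin{equation}\label{frob}
q_0^{\mathsf a}\,\phi(q_0)^{i(\phi)}=R(\nu)^{\mathsf b}\qquad\text{for all }\phi .
\end{equation}
This has two consequences. First, no conjugate of $q_0$ lies on the unit circle. Second, comparing Weil heights, $|i(\phi)|$ does not depend on $\phi$. Now $\mathsf b$ divides $\mathsf a+i(\phi)\ell$, and $\ell$ takes every invertible value modulo $\mathsf b$ as $\phi$ varies. So the only units modulo $\mathsf b$ are $\pm1$, that is, $\mathsf b\in\{1,2,3,4,6\}$.

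For $\phi=\mathrm{Id}$, the number $n':=(\mathsf a+i(\mathrm{Id}))/\mathsf b$ is an integer different from $\nu$, and $q_0^n\equiv q_0^{n'}$. Thus $R(\nu)=q_0^{n'}$, that is, $\nu t=\tanh(n'h)$. Necessarily $n'\ge2$, and so
\[
\frac2{1+\tau}\le\nu<\frac1t .
\]
By \eqref{nu} these inequalities read
\[
9-44\tau^2+2\tau^3+3\tau^4-2\tau^5\ge0,\qquad 9-24\tau+9\tau^2-2\tau^3<0 .
\]
The first polynomial is at most $9-39\tau^2$, so $\tau<1/2$. The second is decreasing and is positive at $2/5$, so $\tau>2/5$. Hence $4/3<\nu<5/3$. In view of the possible denominators, $\nu=3/2$.

Then \eqref{nu} becomes $5\tau^3-13\tau^2-36\tau+18=0$. This cubic has one root in each of the intervals $(-2,-1.9)$, $(0.4,0.5)$ and $(4,5)$. By the rational root test it is irreducible. So $\tau$ has a negative conjugate, and $q_0=(1-t)/(1+t)$ has a conjugate on the unit circle. This contradicts \eqref{frob}.
\end{proof}

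\end{document}
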